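\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\begin{abstract}
We prove that the class group of $\Q(\zeta_n)^+$ has $2$-rank greater than $n/(24\log n)$ for infinitely many $n$, which is optimal up to a factor $O(\log^2 n)$. For every nontrivial finite abelian group $G$, the least $n$ for which this class group contains $G^r$ is $r^{1+o(1)}$. For almost all $n$, the class number exceeds every fixed power of $n$.
\end{abstract}

\title[Large class groups of real cyclotomic fields]{How large are the class groups of\\ real cyclotomic fields?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

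\section{\bf Introduction}

Let $Cl_n^+$ be the class group of $\Q(\zeta_n)^+$ and let $h_n^+$ be its order. How large can this group be? The relative class number satisfies $\log h_n^-\sim\frac14\varphi(n)\log n$ (see \cite[Theorem 4.20]{Wa}). The known values of $h_n^+$ are tiny by comparison, and the computations and heuristics of Schoof \cite{Sc} suggest that $h_p^+=1$ for a majority of primes $p$.

Cornell and Washington \cite{CW} showed that $h_n^+>n^{3/2-\varepsilon}$ for infinitely many $n$. Other lower bounds involve the number $t$ of prime factors of $n$ in a suitable progression. Cornell \cite{C2} proved that the $\ell$-rank of $Cl_n^+$ grows exponentially with $t$ (see also \cite{CR}). Mishra, Schoof and Washington \cite{MSW} proved that every finite abelian group embeds in some $Cl_n^+$, obtaining $(\Z/M\Z)^{(t^2-3t-2)/2}$ when $n$ is a product of $t\ge4$ distinct primes congruent to $1$ modulo $2M$. Since $t\ll\log n/\log\log n$, such bounds give ranks of size only $n^{o(1)}$ when $\ell$ or $M$ is fixed, and we know of no earlier result that gives more. We show that the correct exponent is $1$.

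\begin{thm}\label{thm1}
There are infinitely many $n$ for which the $2$-rank of $Cl_n^+$ is greater than $n/(24\log n)$.
\end{thm}

Minkowski's bound gives $\log h_n^+\ll n\log n$ for all $n$. So the maximal order of $\log h_n^+$ is $n^{1+o(1)}$, the same as that of $\log h_n^-$.

Our second result is a form of the theorem of \cite{MSW} with the best possible exponent in the rank. We write $G^r$ for the direct sum of $r$ copies of $G$.

\begin{thm}\label{thm2}
There is an absolute constant $c$ with the following property. Let $M\ge2$ and $r\ge1$ be integers, and put $X=M^{11}r$. Then $Cl_n^+$ contains $(\Z/M\Z)^r$ for some
$$
n\le X(\log X)^{c\log\log\log X}.
$$
For each nontrivial finite abelian group $G$, the least $n$ such that $Cl_n^+$ contains $G^r$ is $r^{1+o(1)}$ as $r\to\infty$.
\end{thm}

The conductors in these theorems are special. However, among all conductors it is the small class groups that are exceptional.

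\begin{thm}\label{thm3}
Let $G$ be a finite abelian group and let $\varepsilon>0$. For all $n$ outside a set of density zero, $Cl_n^+$ contains $G^r$ for some
$$
r\ge(\log n)^{(1-\varepsilon)\log\log\log n}.
$$
In particular, for every $A$ we have $h_n^+>\exp((\log n)^A)$ for almost all $n$.
\end{thm}

In the last section we show that the ranks of size $n^{1-o(1)}$ in Theorem \ref{thm2} are attained by many conductors.

The algebraic tool is relative genus theory, in the tradition of Furuta \cite{Fu} and Cornell \cite{C1,C3}. The idea of applying it over a subfield in which ramified primes split goes back to \cite{C2,CW}. We work over the whole decomposition field of one or two primes, and choose $n$ so that this field has degree close to $n$. In general two primes are needed to outweigh the units. For the $2$-rank the prime $2$ suffices by itself, because its inertia group is not cyclic, and this accounts for the strength of Theorem \ref{thm1}.

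The method gives nothing when $n$ is a prime power. In particular, we do not settle whether $h_p^+$ is unbounded as $p$ runs through the primes.

\section{\bf Class Groups and Decomposition Fields}

We use freely the fact that a subquotient of a finite abelian group is isomorphic both to a subgroup and to a quotient of that group. We first record the standard upper bound.

\begin{lemma}\label{upper}
For $n\ge3$ we have $h_n^+\le(2n)^{n/2}$.
\end{lemma}

\begin{proof}
The field $K=\Q(\zeta_n)^+$ has degree $d\le n/2$. Its discriminant $\Delta$ is at most $n^d$, by the conductor-discriminant formula. Every ideal class contains an integral ideal of norm at most $\sqrt\Delta$, so
$$
h_n^+\le\sum_{\mathfrak a}\frac{\Delta}{(N\mathfrak a)^2}=\Delta\,\zeta_K(2)\le n^d\zeta(2)^d\le(2n)^{n/2}.\qedhere
$$
\end{proof}

Now write $n=Qm$, where $\gcd(Q,m)=1$ and $m\ge3$. Let $D$ be the subgroup of $(\Z/m\Z)^*$ generated by $-1$ and the primes dividing $Q$. Let $F\subseteq\Q(\zeta_m)$ be its fixed field, and put
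$$
g=g(Q,m)=[F:\Q]=\varphi(m)/\#D.
$$
Then $F$ is totally real, and every prime dividing $Q$ splits completely in $F$. Put $I=(\Z/Q\Z)^*$. After numbering the primes of $F$ above each prime factor of $Q$, we have
$$
V:=(O_F/QO_F)^*\simeq I^g.
$$
The norm map $V\to I$ is the product of the coordinates. Its kernel $V_0$ is a direct summand of $V$ isomorphic to $I^{g-1}$. Let $E$ be the image of $O_F^*$ in $V$.

\begin{prop}\label{prop}
The group $Cl_n^+$ has a subgroup isomorphic to $V_0/(V_0\cap E)$.
\end{prop}

\begin{proof}
Put $K=\Q(\zeta_n)^+$, so $F\subseteq K$. Let $R$ be the ray class field of $F$ for the modulus $QO_F$, with no infinite primes in the modulus. We claim that the abelian extension $RK/K$ is everywhere unramified.

Both $R$ and $K$ are totally real, and $R/F$ is unramified away from $Q$. So we need only consider a prime $q$ with $q^a\,\|\,Q$ and $a\ge1$. Choose any embedding of $\overline\Q$ into $\overline\Q_q$, and let $U$ be the maximal unramified extension of $\Q_q$. Since $q$ splits completely in $F$, we have $F\subseteq\Q_q$. Hence $R\Q_q$ is an abelian extension of $\Q_q$ of conductor dividing $q^a$, and local class field theory gives $R\subseteq U(\zeta_{q^a})$.

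On the other hand, $\zeta_m$ is not real, so $K(\zeta_m)=\Q(\zeta_n)$. Also $\zeta_m\in U$, because $q\nmid m$. Therefore
$$
KU=U(\zeta_n)=U(\zeta_{q^a})\supseteq R.
$$
Thus $RK\Q_q$ is unramified over $K\Q_q$, which proves the claim. It follows that
$$
\Gal(R/R\cap K)\simeq\Gal(RK/K)
$$
is a quotient of $Cl_n^+$.

The Artin map, restricted to unit ideles supported above $Q$, induces a homomorphism $V\to\Gal(R/F)$ with kernel $E$. Let $v\in V_0$. For each $q\mid Q$, lift $g-1$ of the coordinates of $v$ above $q$ to $\Z_q^*$, and lift the last one so that the product of all $g$ lifts is $1$. We obtain a unit idele $u$ of $F$ that represents $v$ and satisfies $N_{F/\Q}(u)=1$. The Artin symbol of $u$ acts on $\Q^{\rm ab}$ as the Artin symbol of $N_{F/\Q}(u)$, so it is trivial on $K$. Hence $V_0/(V_0\cap E)$ embeds in $\Gal(R/R\cap K)$, and is a subquotient of $Cl_n^+$.
\end{proof}

\begin{cor}\label{cor}
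Suppose that $(\Z/Q\Z)^*$ contains $(\Z/M\Z)^2$ and that $g\ge2$. Then $Cl_n^+$ contains $(\Z/M\Z)^{g-2}$.
\end{cor}

\begin{proof}
By Dirichlet's unit theorem, $E$ can be generated by $g$ elements, and therefore so can $V_0\cap E$. The group $V_0\simeq I^{g-1}$ surjects onto $(\Z/M\Z)^{2g-2}$. By the elementary divisor theorem, the quotient of $(\Z/M\Z)^{2g-2}$ by a subgroup with $g$ generators has $(\Z/M\Z)^{g-2}$ as a direct summand. Now apply Proposition \ref{prop}.
\end{proof}

The hypothesis on $Q$ holds when $Q=8$ and $M=2$. It also holds when $Q$ is divisible by two distinct primes congruent to $1$ modulo $M$. Note that the primes dividing $m$ need not be related to $M$ in any way.

\section{\bf Proof of Theorem \ref{thm1}}

Let $k$ be a large prime. Take
$$
Q=8,\qquad m=2^k-1,\qquad n=8(2^k-1).
$$
The group $D$ is generated by $-1$ and $2$, so it has order at most $2k$. By Corollary \ref{cor}, the $2$-rank of $Cl_n^+$ is at least $\varphi(m)/(2k)-2$.

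Every prime factor of $m$ is congruent to $1$ modulo $2k$. Thus there are at most $k\log2/\log(2k)$ such primes, and
$$
\frac{\varphi(m)}{m}\ge1-\sum_{p\mid m}\frac1p\ge1-\frac{\log 2}{2\log(2k)}.
$$
As $k\to\infty$, we therefore have $\varphi(m)\sim n/8$ and $k\sim\log n/\log2$. So the $2$-rank is at least
$$
\left(\frac{\log2}{16}+o(1)\right)\frac n{\log n}.
$$
Since $(\log2)/16>1/24$, the theorem follows. \qed

\section{\bf Proof of Theorem \ref{thm2}}

Now $D$ involves two primes, and we keep it small by making the exponent of $(\Z/m\Z)^*$ small. We use two analytic results.

\begin{itemize}
\item[(a)] (Heath-Brown \cite{HB}) Every reduced residue class modulo $d$ contains a prime that is $O(d^{5.5})$.
\item[(b)] (Adleman, Pomerance and Rumely \cite[Theorem 3]{APR}) There is an absolute constant $c_0$ such that, for every integer $x>100$, there is a positive integer $L\le(\log x)^{c_0\log\log\log x}$ for which the product of the primes $p$ with $(p-1)\mid L$ exceeds $\sqrt x$.
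\end{itemize}

We may assume that $X$ is large, since the finitely many remaining pairs $(M,r)$ can be handled by increasing $r$ and then $c$. By (a), there are primes
$$
q_1\equiv1\pmod{4M},\qquad q_2\equiv1+2M\pmod{4M}
$$
such that $Q=q_1q_2\le c_1M^{11}$, with $c_1$ absolute. Apply (b) with $x=X^4$. We get
$$
L\le(\log X)^{c_2\log\log\log X}=X^{o(1)},
$$
with $c_2$ absolute. The product of the primes $p\nmid Q$ with $(p-1)\mid L$ is at least
$$
X^2/Q\ge Xr/c_1\ge12L^3r.
$$
Each of these primes is at most $L+1\le 2L$. Multiply them together one at a time, and stop as soon as the product reaches $12L^3r$. This gives a squarefree integer $m$, prime to $Q$, with
$$
12L^3r\le m\le24L^4r.
$$

The exponent of $(\Z/m\Z)^*$ divides $L$, so $\#D\le2L^2$. Moreover,
$$
\frac{\varphi(m)}m\ge\prod_{j=2}^{L+1}\left(1-\frac1j\right)=\frac1{L+1}\ge\frac1{2L}.
$$
Hence $g\ge m/(4L^3)\ge3r\ge r+2$. By Corollary \ref{cor}, the group $Cl_n^+$ contains $(\Z/M\Z)^r$ for
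$$
n=Qm\le24c_1XL^4.
$$
This proves the first assertion.

Let $G$ be nontrivial, with exponent $M$ and $s$ generators. Then $G^r$ embeds in $(\Z/M\Z)^{rs}$, hence in $Cl_n^+$ for some $n\le r^{1+o(1)}$. Conversely, if $G^r$ embeds in $Cl_n^+$, then $2^r\le(2n)^{n/2}$ by Lemma \ref{upper}. Therefore $n\gg r/\log r$. \qed

\section{\bf Remarks}

\begin{itemize}
\item[(i)] The phenomenon is visible for moderate conductors. For $k=13$ we have $n=65528$ and $g=315$, so $2^{313}$ divides $h_{65528}^+$. Only the primes $2$ and $8191$ ramify in this field.

\item[(ii)] Let $n$ be a product of $t\ge5$ distinct primes congruent to $1$ modulo $2M$, as in \cite{MSW}, and let $Q$ be the product of two of them. Then $(\Z/m\Z)^*/\{\pm1\}$ surjects onto $(\Z/M\Z)^{t-2}$, so $g\ge M^{t-4}$. Thus Corollary \ref{cor} recovers the exponential growth in $t$ found in \cite{C2}.

\item[(iii)] Every finite abelian group occurs with only two ramified primes. Let $m=p$ be an odd prime. Let $Q=q$ be a prime that splits completely in the field generated by $\zeta_{pM}$ and the $M$th roots of the units of $\Q(\zeta_p)^+$. Then $g=(p-1)/2$, and $E$ consists of $M$th powers in $V$. Since $V_0$ is a direct summand of $V$, the group $V_0\cap E$ consists of $M$th powers in $V_0$. By Proposition \ref{prop}, $Cl_{pq}^+$ contains $(\Z/M\Z)^{(p-3)/2}$.

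\item[(iv)] Genus theory over other subfields cannot improve Theorem \ref{thm1} by much. Let $F'$ be any subfield of $K=\Q(\zeta_n)^+$. If $H/K$ is unramified and $H/F'$ is abelian, then $[H:F']\le h_{F'}\prod e_{\mathfrak p}$, where the $e_{\mathfrak p}$ are the ramification indices in $K/F'$. If $q^a\,\|\,n$, then $F'$ has at most $n/(q^af)$ primes above $q$, where $f$ is the order of $q$ modulo $n/q^a$. Each has $e_{\mathfrak p}\le q^a$, and $q^f>n/q^a$. Treating a possible factor $q^a>\sqrt n$ separately, we find that
$$
\sum_{\mathfrak p}\log e_{\mathfrak p}\ll\sqrt n\log n+\frac n{\log n}\sum_{q\mid n}\frac{\log^2q}q\ll\frac{n(\log\log n)^2}{\log n}.
$$
We do not know whether $\log h_n^+\ll n/\log n$ holds for all $n$.
\end{itemize}

\section{\bf Almost All Conductors}

Here we prove Theorem \ref{thm3}. The point is that $(\Z/n\Z)^*$ is usually far from cyclic. The computation is modeled on the study of Carmichael's function by Erd\H os, Pomerance and Schmutz \cite{EPS}.

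Let $x$ be large and put $y=\log\log x$. For $d\ge2$, let $\omega_d(n)$ be the number of primes $p\equiv1\pmod d$ dividing $n$. With $\ell$ running through the primes, put
$$
W(n)=\sum_{\ell\le y}\omega_\ell(n)\log\ell.
$$

\begin{lemma}\label{typical}
Fix $d\ge2$ and $\delta>0$. All but $o(x)$ of the integers $n\le x$ satisfy $\omega_d(n)\ge2$ and $W(n)\ge(1-\delta)y\log y$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{Po}, uniformly for $b\ge2$,
$$
\sum_{\substack{p\le x\\ p\equiv1\ (\mathrm{mod}\ b)}}\frac1p=\frac y{\varphi(b)}+O(1).
$$
The Tur\'an--Kubilius inequality \cite[Chapter III.3]{Te}, followed by the Cauchy--Schwarz inequality, therefore gives
\begin{equation}\label{TK}
\sum_{n\le x}\left|\omega_b(n)-\frac y{\varphi(b)}\right|\ll x\left(1+\sqrt{\frac y{\varphi(b)}}\right),
\end{equation}
with an absolute implied constant. Taking $b=d$, we see that $\omega_d(n)\ge2$ with $o(x)$ exceptions.

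The estimates of Mertens and Chebyshev give
$$
\sum_{\ell\le y}\frac{y\log\ell}{\ell-1}=y\log y+O(y),\qquad
\sum_{\ell\le y}\left(1+\sqrt{\frac y{\ell-1}}\right)\log\ell\ll y.
$$
Take $b=\ell$ in (\ref{TK}), multiply by $\log\ell$, and sum over $\ell\le y$. We obtain
$$
\sum_{n\le x}|W(n)-y\log y|\ll xy.
$$
Hence $W(n)<(1-\delta)y\log y$ for only $O_\delta(x/\log y)$ integers $n\le x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume that $\varepsilon<1$ and $G\subseteq(\Z/M\Z)^s$, with $M\ge2$ and $s\ge1$. Let $16\le n\le x$ satisfy the conclusions of Lemma \ref{typical} with $d=2M$ and $\delta=\varepsilon/3$. Choose distinct primes $q_1,q_2\equiv1\pmod{2M}$ dividing $n$. Let $Q$ be the largest divisor of $n$ composed of these two primes, and put $m=n/Q$.

For each prime $\ell$, the $\ell$-rank of $(\Z/m\Z)^*$ is at least $\omega_\ell(n)-2$. The group $D$ has three generators, so the $\ell$-rank of $(\Z/m\Z)^*/D$ is at least $\omega_\ell(n)-5$. For large $x$, it follows that
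$$
\log g\ge W(n)-5\sum_{\ell\le y}\log\ell\ge\left(1-\frac\varepsilon2\right)y\log y.
$$
In particular $g\ge2$, which forces $m\ge3$. By Corollary \ref{cor}, the group $Cl_n^+$ contains $G^r$ with
$$
r=\left\lfloor\frac{g-2}s\right\rfloor\ge e^{(1-\varepsilon)y\log y}\ge(\log n)^{(1-\varepsilon)\log\log\log n}.
$$
Taking $G=\Z/2\Z$ gives the assertion about $h_n^+$.
\end{proof}

\section{\bf Counting Conductors with Large Class Groups}

Call $\theta\in(0,1)$ \emph{admissible} if, as $u\to\infty$, there are $u^{1-o(1)}$ primes $p\le u$ such that $p-1$ has no prime factor exceeding $u^\theta$. Baker and Harman \cite{BH} proved that $0.2961$ is admissible. The counting in the next proof follows Erd\H os's approach to Carmichael numbers \cite{Er}.

\begin{thm}\label{thm4}
Let $\theta$ be admissible, let $G$ be a finite abelian group, and let $\varepsilon>0$. For all large $x$, there are at least $x^{1-\theta-\varepsilon}$ integers $n\le x$ such that $Cl_n^+$ contains $G^r$ for some $r\ge x^{1-\varepsilon}$. In particular, there are more than $x^{0.7}$ such integers.
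\end{thm}

\begin{proof}
Suppose $G\subseteq(\Z/M\Z)^s$ with $s\ge1$. Fix distinct primes $q_1,q_2\equiv1\pmod{2M}$ and put $Q=q_1q_2$. Fix $\eta$ with $\theta<\eta<\min(1,\theta+\varepsilon)$, and put $u=(\log x)^{1/\eta}$.

Take the primes $p\le u$ in the definition of admissibility. Discard the smaller half of them, and also $q_1$ and $q_2$. The remaining set $P$ has $u^{1-o(1)}$ elements, and each $p\in P$ satisfies $p-1\ge u^{1-o(1)}$. Let $L$ be the least common multiple of the numbers $p-1$ with $p\in P$. It is a product of at most $u^\theta$ prime powers, each at most $u$. Therefore
$$
\log L\le u^\theta\log u=o(\log x).
$$

Put $t=\lfloor\log(x/Q)/\log u\rfloor$. Then $u^t=x^{1-o(1)}$ and $t\le\log x=u^\eta<\#P$. If $m$ is a product of $t$ distinct primes from $P$, then $Qm\le x$ and
$$
g(Q,m)\ge\frac{\varphi(m)}{2L^2}\ge x^{1-o(1)}.
$$
By Corollary \ref{cor}, the group $Cl_{Qm}^+$ contains $G^r$ with $r=\lfloor(g-2)/s\rfloor\ge x^{1-\varepsilon}$. The number of choices for $m$ is
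$$
\binom{\#P}t\ge\left(\frac{\#P}t\right)^t\ge u^{(1-\eta-o(1))t}=x^{1-\eta-o(1)},
$$
which exceeds $x^{1-\theta-\varepsilon}$ for large $x$. For the last assertion, take $\theta=0.2961$ and $\eta<0.3$.
\end{proof}

A recent preprint \cite{OA} shows that every $\theta\in(0,1)$ is admissible. None of the results above depends on it. Granting it, Theorem \ref{thm4} and Lemma \ref{upper} give
$$
\sum_{n\le x}\log h_n^+=x^{2+o(1)}.
$$
So the plus and minus class numbers then have logarithms with the same exponent on average, as well as at their maxima.

\end{document}
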